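\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{defn*}{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{set}{Setting}
\newtheorem{nota}{Notation}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\PP}{\mathbb P}
\newcommand{\DD}{\mathbb D}
\newcommand{\bV}{\mathbf V}
\newcommand{\bW}{\mathbf W}
\newcommand{\bT}{\mathbf T}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\pr}{\operatorname{pr}}

\title{Patching over Berkovich Spaces of Any Dimension and Quadratic Forms}
\author{Claude}
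\date{Autonomous unpublished manuscript}
\thanks{2020 Mathematics Subject Classification 14G22, 11E08, 14G12}

\begin{document}

\begin{abstract}
We prove a local-global principle for the isotropy of quadratic bundles of large rank on projective varieties of any dimension $d$ over a complete ultrametric field $k$. Over a non-dyadic $p$-adic field the rank required is $2^{d+1}+O(d)$, about half the $u$-invariant of the function field. We then show that the largest $u$-invariant of a function field in $d$ variables over $k$ is $[|k^\times|:|k^\times|^2]$ times the corresponding number for the residue field, provided the residue characteristic is not $2$ and this product is at least $2^{3d+2}$. For curves, results of this kind are due to Harbater, Hartmann and Krashen, to Mehmeti, and to Becher, Daans and Mehmeti.
\end{abstract}

\maketitle

\section*{Introduction}

Field patching \cite{HH} has given a good understanding of quadratic forms over the function field of a curve over a complete ultrametric field $k$. For discretely valued $k$, Harbater, Hartmann and Krashen \cite{HHK} used it to prove a local-global principle for isotropy and to bound the $u$-invariant in terms of the residue field $\widetilde k$. Colliot-Th\'el\`ene, Parimala and Suresh \cite{CTPS} deduced a Hasse principle with respect to discrete valuations. Mehmeti \cite{Meh1} removed the discreteness hypothesis by patching on Berkovich curves, and the exact formula for the $u$-invariant over any non-dyadic Henselian base is in \cite{BDM}.

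Higher dimension is proposed in \cite{Meh1} as a goal of the analytic approach. A first step is \cite{Meh2}, which patches near a fiber of a relative curve. There are also local-global principles in Galois cohomology for some fields of transcendence degree two \cite{HKP}, and Leep \cite{Leep} computed the $u$-invariant of all $p$-adic function fields by a different method. On the negative side, Auel and Suresh \cite{AS} found counterexamples in $2^d$ variables to the Hasse principle in transcendence degree $d$. In this paper we prove a local-global principle for isotropy in every dimension and apply it to the $u$-invariant.

We first fix some terminology. A \emph{quadratic bundle} on a scheme or analytic space is a vector bundle $V$ with a quadratic form $q:V\to L$ taking values in a line bundle. For a point $x$, let $\overline V_x$ be the fiber of $V$ modulo its radical. We write $\rk_x$ for the dimension of $\overline V_x$ and $i_x$ for its Witt index.

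\begin{defn*}
A quadratic bundle on a variety of dimension $d$ is \emph{large} if
\begin{enumerate}
\item it is everywhere non-degenerate, of rank at least $2^{d+1}+2d-1$; or
\item $\rk_x\geqslant 2^{d+1}+4d-1$ for all $x$.
\end{enumerate}
\end{defn*}

For a point $x$ of a $k$-analytic space, let $d_k(x)$ be the sum of the transcendence degree of $\widetilde{\cH(x)}/\widetilde k$ and the rational rank of $|\cH(x)^\times|/|k^\times|$. Our main result is:

\begin{thm*}[Theorem \ref{main}]
Let $k$ be a complete non-trivially valued ultrametric field with $\operatorname{char}k\neq2$. Let $X$ be an integral projective $k$-variety of dimension $d\geqslant1$, with function field $F$. Let $(V,q)$ be a large, generically non-degenerate quadratic bundle on $X$. If
\[ i_x\geqslant 1+d-d_k(x)\quad\text{for all }x\in X^{\mathrm{an}}, \]
then $q$ is isotropic over $F$.
\end{thm*}

Where $d_k(x)=d$, the hypothesis is just local isotropy. At the other points it is often automatic. For example:

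\begin{cor*}[Corollary \ref{padic}]
Let $k$ be a finite extension of $\mathbb Q_p$ with $p\ne2$, and let $d\geqslant2$. A large, generically non-degenerate quadratic bundle on $X$ is isotropic over $F$ if and only if it is isotropic over $F_v$ for all discrete valuations $v$ of $F$ lying over that of $k$.
\end{cor*}

Here $u(F)=2^{d+2}$, so for large $d$ the corollary covers about half of the dimensions in which anisotropic forms exist. Its conclusion fails in rank $2^d$ (Remark \ref{sharp}).

Our second result concerns all quadratic forms, however they degenerate.

\begin{defn*}
The $u$-invariant $u(E)$ of a field $E$ is the supremum of the dimensions of anisotropic quadratic forms over $E$. For a field $K$, let $u_d(K)$ be the supremum of $u(E)$ over all finitely generated extensions $E/K$ of transcendence degree $d$.
\end{defn*}

\begin{thm*}[Theorem \ref{uinv}]
Suppose $\operatorname{char}\widetilde k\neq2$, and set $U_d=[|k^\times|:|k^\times|^2]\cdot u_d(\widetilde k)$. Then, for every $d$,
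\[ U_d\leqslant u_d(k)\leqslant\max(U_d,2^{3d+2}). \]
In particular, $u_d(k)=U_d$ whenever $U_d\geqslant 2^{3d+2}$.
\end{thm*}

Nothing else is assumed about the residue field. We do not prove the equality for $U_d<2^{3d+2}$. Nor do we prove a local-global principle for forms that have no large model.

The first section is devoted to patching on affinoid spaces. As in the Oka principle of complex geometry \cite{Gro}, we combine a Runge theorem with Cartan's lemma. The Runge theorem is proved by induction on the dimension, and each step uses up one hyperbolic plane. This is the origin of the bound $1+d-d_k(x)$.

The second and third sections pass from a big affinoid domain to the projective variety. We cover $X$ by preimages of products of discs and circles. On this cover we construct an isotropic polynomial in auxiliary variables $y_l$ whose linearized equation is surjective. Substituting a high power of a coordinate for each $y_l$ gives an approximate algebraic solution, which Newton's method corrects. We place infinity at closed points with large residue field, a device similar to the conjugate teeth of Koll\'ar \cite{Kol}. The use of type 3 radii, and the descent to a smaller base field, are taken from \cite{Meh1}.

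The fourth section contains the local-global principles. In the fifth we construct large models for forms of high dimension, and in the sixth we apply them to the $u$-invariant.

\medskip
\noindent\textbf{Conventions.} Throughout, $k$ is a complete non-trivially valued ultrametric field with $\operatorname{char}k\ne2$. Analytic spaces are those of Berkovich \cite{Ber90}. Their dimension is the supremum of the $d_k(x)$; see \cite{Duc} for its properties. We recall that linear maps between finite modules over an affinoid algebra are continuous and open onto their closed image.

The polar form of $q$ is $b(v,v')=q(v+v')-q(v)-q(v')$. A section $s$ of $V$ is \emph{regular} if $b(s,\cdot):V\to L$ is surjective. A \emph{solution} is a regular section with $q(s)=0$. We use without comment the Tsen--Lang theorem, and Springer's theorems on odd degree extensions and on Henselian fields \cite{Lam}. We also use Gabber's theorem \cite[Theorems 2.1 and 2.4]{IT} in the following form. Let $\mathcal X$ be an integral scheme, projective and flat over a field or a complete discrete valuation ring in which $2$ is invertible, and let $Z\subsetneq\mathcal X$ be closed. Then there is a projective alteration $\mathcal X'\to\mathcal X$ of odd degree, with $\mathcal X'$ regular and integral, such that the preimage of $Z$ lies in a strict normal crossings divisor.

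\section{Patching over Affinoid Spaces}

The aim of this section is the following result.

\begin{thm}\label{oka}
Let $\cA=\mathcal M(A)$ be a strict $k$-affinoid space of dimension at most $\delta$. Let $(V,q)$ be a quadratic bundle on $\cA$ with $\rk_x\geqslant2\delta+3$ for all $x$. Let $I\subseteq A$ be an ideal and $\bar s$ a solution over $A/I$. Suppose that $i_x\geqslant1+\delta-d_k(x)$ for all $x$ outside the zero locus of $I$. Then:
\begin{enumerate}
\item $\bar s$ lifts to a solution on $\cA$;
\item for any strict Weierstrass domain $\cA'\subseteq\cA$, the solutions on $\cA$ lifting $\bar s$ are dense among those on $\cA'$.
\end{enumerate}
\end{thm}

The case $I=A$ is allowed. We begin with three tools that will be used throughout.

\begin{lm}\label{newton}
Let $q:E\to E'$ be a quadratic map of $k$-Banach spaces with $|q(v)|\leqslant|v|^2$ and $|b(v,v')|\leqslant|v||v'|$. Let $s\in E$, and let $E_1\subseteq E$ and $E_1'\subseteq E'$ be closed subspaces with $q(s+E_1)\subseteq E_1'$. Suppose every $e\in E_1'$ equals $b(s,v)$ for some $v\in E_1$ with $|v|\leqslant C|e|$. If $|q(s)|<C^{-2}$, there is $s'\in s+E_1$ with $q(s')=0$ and $|s'-s|\leqslant C|q(s)|$.
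\end{lm}

\begin{proof}
Set $s_0=s$ and $s_{j+1}=s_j-v_j$, where $b(s,v_j)=q(s_j)$ and $|v_j|\leqslant C|q(s_j)|$. Then $q(s_{j+1})=q(v_j)-b(s_j-s,v_j)$. By induction, $|q(s_{j+1})|\leqslant C^2|q(s)||q(s_j)|$, so $(s_j)$ converges to a suitable $s'$.
\end{proof}

Note that a linear map which is surjective with bound $C$, in the above sense, remains so after a perturbation of norm less than $1/C$.

\begin{lm}\label{genpos}
Let $\cA$ be a $k$-affinoid space with $d_k(x)\geqslant\dim\cA-e$ for all $x\in\cA$. Let $\DD$ be a closed polydisc over $k$. Let $Z\subseteq\cA\times\DD$ be a Zariski closed subset whose fibers over $\cA$ have codimension greater than $e$. Then $Z\cap(\cA\times\{\lambda\})=\emptyset$ for some $\lambda\in\DD(k)$. One $\lambda$ can be chosen for finitely many pairs $(\cA,Z)$.
\end{lm}

\begin{proof}
We have $\dim Z<\dim\cA-e+\dim\DD$. An irreducible component of $Z$ lies in at most one hyperplane $\lambda_1=c$, so all but finitely many such hyperplanes cut the dimension down. After fixing all the coordinates in this way, we are left with a closed subset of $\cA$ of dimension less than $\dim\cA-e$. It must be empty.
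\end{proof}

\begin{rem}\label{cayley}
Let $\mathfrak o$ be the finite $A$-module of endomorphisms of $V$ that are skew for $b$. The Cayley transform $c(\xi)=(1+\xi)(1-\xi)^{-1}$ identifies small elements of $\mathfrak o$ with isometries close to $1$. The endomorphisms
\[ v\mapsto \ell(b(v,e))e'-\ell(b(v,e'))e\qquad(e,e'\in V,\ \ell\in L^\vee) \]
span $\mathfrak{so}(\overline V_x)$ at every point. Let $\xi_\lambda=\sum\lambda_j\xi_j$, where the $\xi_j$ generate $\mathfrak o$ and $\lambda$ runs through a small polydisc. Then $\lambda\mapsto c(\xi_\lambda)$ induces a smooth morphism to $\mathrm{SO}(\overline V_x)$ for every $x$. With generators of $I\mathfrak o$, the same holds outside the zero locus of $I$.
\end{rem}

We prove Theorem \ref{oka} by induction on $\delta$, starting from the empty space. Until the end of the section, all solutions of $V$ are required to lift $\bar s$.

\begin{lm}\label{runge}
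Assume Theorem \ref{oka} for $\delta-1$. If there is a solution $s$ on $\cA$, then (2) holds.
\end{lm}

\begin{proof}
The solution $s$ splits off a hyperbolic plane. Thus $V=A\oplus L\oplus V_0$, with $s=(1,0,0)$ and $q(\alpha,\beta,z)=\alpha\beta+q_0(z)$. Let $v'=(\alpha',\beta',z')$ be a solution on $\cA'$.

The locus $\alpha=0$, $b(z,\cdot)=0$ is a single point of the projective quadric of $\overline V_x$, and this quadric has dimension greater than $\delta$. The section $v'$ avoids that locus over the zeros of $I$. By Remark \ref{cayley} and Lemma \ref{genpos}, after a small isometry congruent to $1$ modulo $I$, it avoids it everywhere. Then $b(v',\cdot)$ maps $IL\oplus IV_0$ onto $IL$ over $\cA'$.

Choose $\alpha\in1+I$ close to $\alpha'$ on $\cA'$ and not identically zero on any irreducible component of $\cA$. By Lemma \ref{newton}, after a small change of $\beta'$ and $z'$, we may assume $\alpha'=\alpha$. From now on $\alpha$ is fixed.

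The space $\Delta=\mathcal M(A/\alpha)$ has dimension at most $\delta-1$ and does not meet the zeros of $I$. On $\Delta$, the bundle $V_0$ satisfies the hypotheses of the theorem for $\delta-1$ and the unit ideal. Moreover, $z'$ is a solution of $V_0$ on $\Delta\cap\cA'$. So there is a solution $\bar z$ of $V_0$ on $\Delta$ that is as close to $z'$ as we wish.

The map $IV_0\to V_0/\alpha V_0$ is surjective with kernel $\alpha IV_0$. Lift $\bar z$ to $z_1\in IV_0$. On $\cA'$, the difference $z'-z_1$ is the sum of a small element and an element of $\alpha IV_0(\cA')$. Approximating the latter by an element of $\alpha IV_0$, we get a lift $z\in IV_0$ of $\bar z$ that is close to $z'$.

Now $q_0(z)=-\alpha\beta$ for some $\beta\in IL$, and $\alpha(\beta-\beta')$ is small on $\cA'$. Hence $\beta-\beta'$ is close to an element killed by $\alpha$. By flatness, the kernel of $\alpha$ on $IL$ is dense in its kernel on $IL(\cA')$. We may therefore choose $\beta$ close to $\beta'$. The section $(\alpha,\beta,z)$ is isotropic and close to $v'$. It is regular because $\bar z$ is regular on $\Delta$.
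\end{proof}

\begin{lm}\label{cartan}
Assume Theorem \ref{oka} for $\delta-1$. Let $f\in A$. If there are solutions on $\cA_1=\{|f|\leqslant1\}$ and on $\cA_2=\{|f|\geqslant1\}$, then there is one on $\cA$.
\end{lm}

\begin{proof}
Fix a solution $s_1$ on $\cA_1$. The intersection $\cA_{12}$ is a Weierstrass domain of $\cA_2$. By Lemma \ref{runge}, there is a solution $s_2$ on $\cA_2$ arbitrarily close to $s_1$ on $\cA_{12}$. In the splitting attached to $s_1$, write $s_2=\alpha\cdot(1,-q_0(z),z)$. The isometry
\[ (a,\ell,v)\mapsto\big(a,\ \ell-b(z,v)-aq_0(z),\ v+az\big), \]
preceded by $(a,\ell,v)\mapsto(\alpha a,\alpha^{-1}\ell,v)$, sends $s_1$ to $s_2$. Call this composite $g$. It is close to $1$ and congruent to $1$ modulo $I$.

Write $g=c(\xi)$. Tate's acyclicity theorem for the module $\mathfrak o\cap I\operatorname{End}(V)$ gives $\xi=\xi_1-\xi_2$, with $\xi_j$ defined on $\cA_j$ and $|\xi_j|=O(|\xi|)$. Then $c(\xi_2)\,g\,c(\xi_1)^{-1}=1+O(|\xi|^2)$. The constants do not depend on $s_2$. Iterating, we obtain $g=g_2^{-1}g_1$, where $g_j$ is an isometry on $\cA_j$ congruent to $1$ modulo $I$. The solutions $g_1s_1$ and $g_2s_2$ glue.
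\end{proof}

\begin{proof}[Proof of Theorem \ref{oka}]
The local ring at a point $x$ is Henselian, and its residue field is a dense Henselian subfield of $\cH(x)$ \cite[Theorems 2.1.5 and 2.3.3]{Ber93}. So there is a solution near $x$: we lift $\bar s$ if $x$ is a zero of $I$, and we use $i_x\geqslant1$ otherwise. Thus solutions exist on the members of a finite strict affinoid cover.

By \cite[8.2.2]{BGR}, there is a Laurent cover of $\cA$ such that, on each of its members, the given cover is refined by a Laurent cover. Solutions on the members of a Laurent cover give one on their union, by repeated use of Lemma \ref{cartan}. This proves (1), and (2) follows from Lemma \ref{runge}.
\end{proof}

\section{Free Polynomial Maps}

This section contains the linear algebra needed to make analytic solutions algebraic. We fix $n\geqslant0$ and work over an algebraically closed field of characteristic different from $2$.

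\begin{nota}
A \emph{face} is an element $\sigma\in\{0,*,\infty\}^n$. We write $|\sigma|$ for its number of stars, and $\tau\leqslant\sigma$ if $\tau$ is obtained by replacing some stars of $\sigma$ by $0$ or $\infty$. Consider monomials $y^\alpha$ with $\alpha\in[0,a]^n$. The \emph{type} $\sigma(\alpha)$ is the face whose $l$-th entry is $0$ if $\alpha_l=0$, is $\infty$ if $\alpha_l=a$, and is $*$ otherwise.

Let $\cP_a(\sigma)$ be the span of the monomials of type at most $\sigma$. We identify it with the polynomials of degree at most $a$ in each starred variable. Discarding monomials gives restriction maps $f\mapsto f_\tau$, which respect products. The monomials of type exactly $\sigma$ span $y_\sigma\cP_{a-2}(\sigma)$, where $y_\sigma$ is the product of the starred variables. Set
\[ \cP_a(\partial\sigma)=\cP_a(\sigma)/y_\sigma\cP_{a-2}(\sigma)=\bigoplus_{\tau<\sigma}y_\tau\cP_{a-2}(\tau). \]
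Multiplication by $f$ is \emph{triangular}: it sends a monomial of type $\tau$ to terms of type at least $\tau$, and the part of type $\tau$ is given by multiplication by $f_\tau$.
\end{nota}

\begin{lm}\label{generate}
Let $|\sigma|=i$ and $j\geqslant1$. If $a$ is large, then $2^i+1$ general elements $f_\nu\in\cP_a(\sigma)$ satisfy $\sum_\nu f_\nu\cP_{a-j}(\sigma)=\cP_{2a-j}(\sigma)$.
\end{lm}

\begin{proof}
One example suffices. Take first the $2^i$ monomials with exponents in $\{0,a\}^i$. Their multiples give all $y^c$, except those for which some coordinate of $c$ lies in the gap $G=\{a-j+1,\dots,a-1\}$. Let the last polynomial be $\sum f_ey^e$. We need the matrix $(f_{c-m})$ to have independent rows, where $c$ runs through the missing exponents and $m$ through $[0,a-j]^i$.

Define a relation $c\sim m$ between integers of $[0,2a-j]$ and of $[0,a-j]$ as follows. For $c\leqslant a-j$, set $c\sim\lfloor c/3\rfloor$. For $c\geqslant a$, set $c\sim a-j-\lfloor(2a-j-c)/3\rfloor$. To the elements of $G$ assign, in increasing order, disjoint intervals of $3^i$ integers in the unused middle third. In all cases $0\leqslant c-m\leqslant a$.

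This relation is a strictly increasing sequence of blocks $C\times M$ in which $C$ or $M$ is a singleton. Let $\psi$ be a convex piecewise linear function with slope $m$ between two elements of a block $C\times\{m\}$, and slope $\max M+\frac12$ between a block $C\times M$ and the next one. Let $\psi^*$ be its Legendre transform. For every $m$ that occurs in a block,
\[ (c-m)^2\geqslant\big(c^2-2\psi(c)\big)+\big(m^2-2\psi^*(m)\big), \]
with equality if and only if $c\sim m$.

Keep only the columns all of whose coordinates occur in blocks. Put $f_e=\xi_ez^{\sum e_l^2}$, with indeterminates $\xi_e$ and $z$. By the inequality, after rescaling rows and columns by powers of $z$ we can set $z=0$. The entries that survive are the $\xi_{c-m}$ with $c_l\sim m_l$ for all $l$. This matrix is block diagonal. Each block has at most $3^i$ rows and at least $3^i$ columns, and its entries are distinct indeterminates. So the rows are independent.
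\end{proof}

Fix $\kappa$ such that Lemma \ref{generate} holds with $a=\kappa-2$ for all $\sigma$ and all $j\leqslant2n+2$. Set
\[ j(\sigma)=2(n-|\sigma|)+2,\qquad g(\sigma)=2^{|\sigma|}+|\sigma|,\qquad w=2^n+n+1. \]
Let $W$ be a non-degenerate quadratic space of dimension greater than $2w$.

\begin{defn}
An element $\varphi\in W\otimes\cP_\kappa(\sigma)$ is \emph{free along} a subspace $S\subseteq W$ if
\begin{equation}\label{free}
b(\varphi,\cdot):S\otimes\cP_{\kappa-j}(\sigma)\longrightarrow\cP_{2\kappa-j}(\sigma)
\end{equation}
is surjective for $j=j(\sigma)$. It is \emph{free} if it is free along some totally isotropic subspace of dimension $g(\sigma)$.
\end{defn}

Surjectivity of \eqref{free} for one $j$ implies it for all smaller $j$. If $|\sigma|=0$, free means non-zero. Over a field that is not algebraically closed, these terms refer to an algebraic closure.

\begin{lm}\label{extend}
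Let $|\sigma|\geqslant1$ and $\varphi\in W\otimes\cP_\kappa(\sigma)$. If $\varphi_\tau$ is free for all $\tau<\sigma$, then $\varphi+y_\sigma\psi$ is free for some $\psi\in W\otimes\cP_{\kappa-2}(\sigma)$.
\end{lm}

\begin{proof}
Set $i=|\sigma|$ and $j=j(\sigma)$. The isotropic Grassmannians involved are irreducible. So there is a totally isotropic $S_1$ of dimension $2^{i-1}+i-1$ along which all the $\varphi_\tau$ are free. Extend it to a totally isotropic $S=S_1\oplus S_2$ with $\dim S_2=2^{i-1}+1$. Then $\dim S=g(\sigma)$. Let $p=b(\varphi,\cdot)|_S$. We claim that for general $p'\in S^\vee\otimes\cP_{\kappa-2}(\sigma)$, both maps
\begin{align*}
p'&:S\otimes\cP_{\kappa-j-2}(\sigma)\to\cP_{2\kappa-j-4}(\sigma),\\
(p',p)&:S\otimes\cP_{\kappa-j}(\partial\sigma)\to\cP_{2\kappa-j-2}(\partial\sigma)\oplus\cP_{2\kappa-j}(\partial\sigma)
\end{align*}
are surjective. For the first, this is Lemma \ref{generate}. For the second, take $p'$ zero on $S_1$ and general on $S_2$. By triangularity and Lemma \ref{generate}, $p'$ maps the $S_2$-part onto the first summand. By triangularity and $j(\tau)\geqslant j+2$, $p$ maps the $S_1$-part onto the second. This proves the claim.

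It follows that
\[ (p',p):S\otimes\cP_{\kappa-j}(\sigma)\to\cP_{2\kappa-j-2}(\sigma)\oplus\cP_{2\kappa-j}(\partial\sigma) \]
is surjective. This map is the limit as $\lambda\to\infty$ of $p+\lambda y_\sigma p'$, once the terms of type $\sigma$ are divided by $\lambda y_\sigma$. So $p+\lambda y_\sigma p'$ is surjective for general $\lambda$. Take $\psi$ with $b(\psi,\cdot)|_S=\lambda p'$.
\end{proof}

The next lemma is a form of the Grassmannian technique of Riedl and Yang \cite{RY}. Let $R$ be a finite-dimensional vector space, possibly zero. For $1\leqslant e\leqslant w$, let $\cG_e$ be the irreducible variety of pairs $(S,p)$, where $S\subseteq W$ is totally isotropic of dimension $e$ and $p:S\to R$ is linear.

\begin{lm}\label{codim}
Let $B_g\subsetneq\cG_g$ be closed. For $g\leqslant e\leqslant w$, let $B_e\subseteq\cG_e$ consist of the pairs all of whose $g$-dimensional restrictions lie in $B_g$. Then $B_e$ is closed of codimension at least $e-g+1$.
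\end{lm}

\begin{proof}
The variety of elements of $\cG_{e+1}$ with a chosen hyperplane is smooth with irreducible fibers over both $\cG_{e+1}$ and $\cG_e$. Hence $B_{e+1}$ is closed if $B_e$ is, and its preimage lies in that of $B_e$. Suppose a component $C$ of $B_{e+1}$ has the same codimension as $B_e$. Then its preimage is the preimage of a component of $B_e$. So $C$ is stable under replacing a pair by another one that agrees with it on a hyperplane. Any two pairs are connected by such replacements. Thus $C=\cG_{e+1}$, a contradiction.
\end{proof}

\section{Patching at Infinity}

The aim of this section is to prove:

\begin{thm}\label{alg}
Let $(V,q)$ be a large quadratic bundle on an integral projective $k$-variety $X$ of dimension $d\geqslant1$. Suppose that for every strict $k$-affinoid space $\cA$ of dimension at most $d$ with a morphism to $X$, there is a line bundle $M$ on $X$ such that $V\otimes M$ has a solution on $\cA$. Then $V$ has a solution over the function field of $X$.
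\end{thm}

We put $n=d-1$ and keep $\kappa$ and $w=2^{d-1}+d$ from Section 2.

\subsection{The cover}
We first reduce to the following situation.

\begin{set}\label{setA}
We have $\rk_x>2w$ for all $x$. There are a finite morphism $t=(t_0,\dots,t_n):X\to(\PP^1)^d$ and radii $r_0,\dots,r_n$, multiplicatively independent modulo $|k^\times|$, such that:
\begin{enumerate}
\item[(a)] $V$ has a solution on $\{|t_l|\leqslant r_l\text{ for all }l\}$;
\item[(b)] for each $l$, on the base change of $X$ along $t_l$ to the ring $\cO(\{|t_l|\geqslant r_l\})$, there is a vector bundle $T_l\to V$ on which $q$ vanishes, and whose image in every $\overline V_x$ has dimension at least $w$.
\end{enumerate}
\end{set}

\begin{lm}
It suffices to prove the conclusion of Theorem \ref{alg} in Setting \ref{setA}.
\end{lm}

\begin{proof}
In case (1) of the definition of large, set $V_1=V$. In case (2), let $\rho=2^{d+1}+4d-1$, and let $V_1=\cO(-e)^\rho\to V$ be general with $e$ large. Consider the $\rho$-tuples in $\overline V_x$ whose span has dimension $\rho-a$ and a radical of dimension $a'$. They have codimension at least $a^2+a'(a'+1)/2\geqslant a+a'$. So the form on $V_1$ is generically non-degenerate and has corank at most $d$ everywhere.

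By Tsen--Lang, there is a finite separable extension $k'=k[\theta]/(\mu)$ over which the generic anisotropic part of $V_1$ has dimension at most $2^d$. The generic Witt index is then at least $w$ in case (1), and at least $w+d$ in case (2). An isotropic subspace of this dimension is a rational section of the Weil restriction of a Grassmann bundle. Replace $X$ by the closure of that section. We obtain a totally isotropic subbundle $T\subseteq V_1$ on $X_{k'}$ whose image in every $\overline V_x$ has dimension at least $w$.

Next, choose $d$ pencils of hypersurfaces of degree $d$, one after the other, such that members of the first $l$ pencils always cut $X$ in dimension at most $d-l$. This is possible because the forms of degree $d$ vanishing on a given variety of positive dimension have codimension at least $d+1$. At each step the forms to be avoided therefore have codimension at least $2$. Replace $X$ by the closure of the graph of the pencils. We get a finite morphism $(t'_0,\dots,t'_n)$ to $(\PP^1)^d$.

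Set $t_l=1/\mu(t'_l)$. For $r$ large, $\mu$ has a root in the affinoid algebra of $\{|\mu(t'_l)|\leqslant1/r\}$, by Hensel's lemma. Pulling back $T$ gives (b) for all radii $r_l\geqslant r$. Take $r'>r$ in $|k^\times|$. After twisting by a line bundle, $V$ has a solution on $\{|t_l|\leqslant r'\text{ for all }l\}$.

All these data involve countably many elements of $k$. They descend to a complete non-trivially valued subfield with countable value group, and it suffices to work over that subfield. There we can choose independent radii between $r$ and $r'$.
\end{proof}

For a face $\sigma$, let $D_\sigma\subseteq(\PP^1)^{d,\mathrm{an}}$ be defined by $|t_0|\leqslant r_0$ and, for $l\geqslant1$, by
\[ |t_l|\leqslant r_l,\quad|t_l|=r_l,\quad|t_l|\geqslant r_l\qquad\text{when }\sigma_l=0,\ *,\ \infty\text{ respectively}. \]
Set $X_\sigma=t^{-1}(D_\sigma)$ and $X'_\sigma=X_\sigma\cap\{|t_0|=r_0\}$. These are affinoid spaces, and $X_\sigma\subseteq X_\tau$ if $\tau\leqslant\sigma$. By the choice of radii, Lemma \ref{genpos} applies to $X_\sigma$ with $e=d-|\sigma|$, and to $X'_\sigma$ with $e=n-|\sigma|$.

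Let $A=k\{r_0^{-1}t_0\}$ and $A'=k\{r_0t_0^{-1}\}$. Both lie in the field $H=k\{r_0^{-1}t_0,r_0t_0^{-1}\}$. Write $V(D)$ for the sections of $V$ with poles of order at most $D$ along each of $t_1=\infty,\dots,t_n=\infty$. We replace $V,T_l,L$ by $V(e),T_l(e),L(2e)$ with $e$ large. Then $t_*V$ and $t_*L$ are globally generated on $\mathbb A^1\times(\PP^1)^n$, and $t_*T_0$ is globally generated on $(\PP^1)^n_H$.

\subsection{A polynomial solution}
Consider the Banach spaces
\[ V[\kappa]=\bigoplus_{\alpha\in[0,\kappa]^n}V(X_{\sigma(\alpha)})\,y^\alpha,\qquad L[2\kappa]=\bigoplus_{\gamma\in[0,2\kappa]^n}L(X_{\sigma(\gamma)})\,y^\gamma. \]
The type of a product is at least that of each factor, so $q$ maps $V[\kappa]$ to $L[2\kappa]$. An element $\Phi\in V[\kappa]$ has restrictions $\Phi_\sigma\in V(X_\sigma)\otimes\cP_\kappa(\sigma)$. Freeness of $\Phi_\sigma$ at $x$ refers to its image in $\overline V_x\otimes\cP_\kappa(\sigma)$.

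\begin{prop}\label{Phi}
There is $\Phi\in V[\kappa]$ with $q(\Phi)=0$ such that, for all $\sigma$:
\begin{enumerate}
\item $\Phi_\sigma$ is free at every point of $X_\sigma$;
\item $\Phi_\sigma$ is free along the image of $T_0$ at every point of $X'_\sigma$.
\end{enumerate}
\end{prop}

\begin{proof}
We first obtain (1), by induction on $|\sigma|$. For $\sigma=(0,\dots,0)$, use the solution in (a). For any other $\sigma$, one of the bundles $T_1,\dots,T_n$ is defined on $X_\sigma$; call it $T$. If $|\sigma|=0$, then $T$ has a section that is regular in $V$, by Lemma \ref{genpos} and $w>d$.

Let $|\sigma|\geqslant1$. Let $\varphi$ be the sum of the terms of type less than $\sigma$, which have already been constructed. Let $\lambda$ run through a small polydisc of coefficients for generators of $\mathfrak o\oplus(V(X_\sigma)\otimes\cP_{\kappa-2}(\sigma))$, and let $(\xi_\lambda,\psi_\lambda)$ be the corresponding element. Let $Z$ be the set of $(x,\lambda)$ such that $\varphi+y_\sigma\psi_\lambda$ is not free along the span of any $g(\sigma)$ vectors of $c(\xi_\lambda)T_x$. It is defined by the vanishing of minors, so it is Zariski closed.

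Fix $x$, and a subspace $S$ of dimension $w$ in the image of $T_x$. Take $R=\cP_{\kappa-2}(\sigma)$. By Remark \ref{cayley},
\[ \lambda\mapsto\big(c(\xi_\lambda)S,\ b(\psi_\lambda,\cdot)\big) \]
is a smooth morphism to $\cG_w$. By Lemmas \ref{extend} and \ref{codim}, the fiber of $Z$ over $x$ has codimension at least $w-g(\sigma)+1>d-|\sigma|$. So some $\lambda$ over $k$ avoids $Z$.

Set $\varphi'=\varphi+y_\sigma\psi_\lambda$. By induction $q(\varphi')=y_\sigma f$ for some $f\in L(X_\sigma)\otimes\cP_{2\kappa-2}(\sigma)$. By \eqref{free} with $j=2$ and Nakayama's lemma, there is $\vartheta\in c(\xi_\lambda)T(X_\sigma)\otimes\cP_{\kappa-2}(\sigma)$ with $b(\varphi',\vartheta)=-f$. Then $\Phi_\sigma=\varphi'+y_\sigma\vartheta$ is isotropic. It pairs with $c(\xi_\lambda)T$ as $\varphi'$ does, so it is free. This gives (1).

By triangularity, (1) has the following consequence.
\begin{itemize}
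\item[($\star$)] Every term of type $\sigma$ in $L[2\kappa]$ equals $b(\Phi,\Psi)$ for some $\Psi\in V[\kappa]$ all of whose terms have type at least $\sigma$.
\end{itemize}

To obtain (2) we deform $\Phi$. For each $\tau$, take generators of the kernel of $b(\Phi_\tau,\cdot)$ on $V(X_\tau)\otimes y_\tau\cP_{\kappa-2}(\tau)$. Using ($\star$), add terms of larger type to turn them into elements $\Xi_\nu$ of the kernel of $b(\Phi,\cdot)$. Lemma \ref{newton}, with coefficients in the algebra of a small polydisc, gives an analytic family
\[ \Phi^\lambda=\Phi+\textstyle\sum\lambda_\nu\Xi_\nu+O(\lambda^2),\qquad q(\Phi^\lambda)=0. \]

For $x\in X_\sigma$, the free isotropic elements of $V_x\otimes\cP_\kappa(\sigma)$ form a smooth variety $Y_x$. By triangularity, the $\Xi_\nu$ span its tangent space at $\Phi_\sigma(x)$. Since $X_\sigma$ is compact, after shrinking the polydisc, $\lambda\mapsto\Phi^\lambda_\sigma(x)$ is a smooth morphism to $Y_x$ for all $\sigma$ and $x$.

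Let $x\in X'_\sigma$. A complement to the radical of $V_x$ makes $\mathrm{SO}(\overline V_x)$ act on $Y_x$. Fix an element of $Y_x$. By Lemma \ref{codim} with $R=0$, the group elements that move it to one not free along $T_0$ have codimension at least $w-g(\sigma)+1$. The action morphism is flat. So the elements of $Y_x$ that are not free along $T_0$ have codimension at least $w-g(\sigma)+1>n-|\sigma|$. We conclude by Lemma \ref{genpos}.
\end{proof}

\subsection{Substitution}
We now eliminate the auxiliary variables. Let $X_A$ and $X_H$ be the base changes of $X$ along $t_0$.

\begin{prop}\label{subst}
For some $D$ there is $s\in H^0(X_A,V(D))$ with $q(s)=0$, such that
\[ b(s,\cdot):H^0(X_H,T_0(D))\to H^0(X_H,L(2D)) \]
is surjective.
\end{prop}

\begin{proof}
Fix global generators $v_\nu$ of $t_*V$ on $\mathbb A^1\times(\PP^1)^n$. Fix generators $f_\beta$ of the $k[t_0]$-module of global sections of $t_*L$, including all $q(v_\nu)$ and $b(v_\nu,v_{\nu'})$. Let $E_D$ be the space of formal combinations of the $v_\nu$ whose coefficients lie in $A[t_1,\dots,t_n]$ and have degree at most $D$ in each variable. Give it the Gauss norm of radii $r_l$. Let $E'_D\subseteq H^0(X_A,L(2D))$ consist of the combinations of the $f_\beta$ with coefficients of degree at most $2D$, with the quotient norm. Then $q:E_D\to E'_D$ is normalized as in Lemma \ref{newton}. By Serre vanishing, $E'_D=H^0(X_A,L(2D))$ for $D$ large.

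Call a function on $D_\sigma$ \emph{algebraic} if it is a Laurent polynomial over $A$ in which $t_l$ has only exponents $\geqslant0$ when $\sigma_l=0$, and only exponents $\leqslant0$ when $\sigma_l=\infty$. These form a dense subring over which $\cO(D_\sigma)$ is flat. So algebraic relations among the $f_\beta$ are dense among analytic ones. Hence an algebraic combination of the $f_\beta$ that is small on $X_\sigma$ can be rewritten with small algebraic coefficients.

By ($\star$), choose $\Psi_{\gamma\beta}$, with terms of type at least $\sigma(\gamma)$, such that $b(\Phi,\Psi_{\gamma\beta})=y^\gamma f_\beta$. Let $\varepsilon>0$. Approximate $\Phi$ and the $\Psi_{\gamma\beta}$ term by term by algebraic combinations $\Phi'$ and $\Psi'_{\gamma\beta}$ of the $v_\nu$. We can do so in such a way that
\[ q(\Phi')\quad\text{and}\quad \Theta_{\gamma\beta}=b(\Phi',\Psi'_{\gamma\beta})-y^\gamma f_\beta \]
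have algebraic coefficients of norm at most $\varepsilon$. The terms of $\Theta_{\gamma\beta}$ have type at least $\sigma(\gamma)$.

Let $N$ be large, at least twice the absolute value of every exponent of $t_1,\dots,t_n$ occurring in these expressions. Set $D=\kappa N$. Substitute $y_l=c_lt_l^N$, where $c_l\in k$ is chosen so that $|c_l|r_l^N$ stays in a fixed compact subset of $\mathbb R_{>0}$. Then $\Phi'$ becomes an element $s_N\in E_D$ with $|q(s_N)|\leqslant C\varepsilon$. Here and below, $C$ denotes constants independent of $\varepsilon$ and $N$.

Let $m\in[0,2D]^n$. Write $m=N\gamma+e$ with $\gamma\in[0,2\kappa]^n$ and $|e_l|\leqslant N/2$. Then $e_l\geqslant0$ if $\gamma_l=0$, and $e_l\leqslant0$ if $\gamma_l=2\kappa$. We claim that, after substitution, $t^e\Psi'_{\gamma\beta}$ lies in $E_D$. Consider its term in $y^\alpha$ and an index $l$.
\begin{itemize}
\item If $0<\alpha_l<\kappa$, the exponents of $t_l$ lie in $[0,D]$ by the choice of $N$.
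\item If $\alpha_l=0$, then $\gamma_l=0$, so $e_l\geqslant0$. The coefficient is a polynomial in $t_l$. So the exponents lie in $[0,N]$.
\item If $\alpha_l=\kappa$, they lie in $[D-N,D]$ by symmetry.
\end{itemize}
In the same way, $t^e\Theta_{\gamma\beta}$ has exponents in $[0,2D]^n$. Dividing by $c^\gamma$, we have found $v\in E_D$ with
\[ |v|\leqslant Cr^m,\qquad|b(s_N,v)-t^mf_\beta|\leqslant C\varepsilon r^m. \]
For small $\varepsilon$, successive approximation shows that $b(s_N,\cdot):E_D\to E'_D$ is surjective with bound $C$. Lemma \ref{newton} gives $s\in E_D$ with $q(s)=0$ and $|s-s_N|\leqslant C\varepsilon$.

By Proposition \ref{Phi}(2), statement ($\star$) also holds on the spaces $X'_\sigma$ with $\Psi$ taking values in $T_0$. Run the same argument simultaneously with $H$ in place of $A$, and with generators of $t_*T_0$ in place of the $v_\nu$ in the expressions for the $\Psi_{\gamma\beta}$. It shows that $b(s_N,\cdot)$ maps combinations of these generators of degree at most $D$ onto $H^0(X_H,L(2D))$, with bound $C$. For small $\varepsilon$ the same holds for $b(s,\cdot)$.
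\end{proof}

\subsection{The last variable}
It remains to patch over the $t_0$-line. The following is a variant of \cite[Theorem 2.5]{HHK} and of the factorization result in \cite[Section 1]{Meh1}. Set $K=k(t_0)$, $M=\operatorname{Frac}A$ and $M'=\operatorname{Frac}A'$. By Weierstrass preparation, $M=K\cdot A$ and $M'=K\cdot A'$. Comparing Laurent expansions gives $M\cap M'=K$ in $H$. Also, $M'$ is dense in $H$.

\begin{lm}\label{last}
Let $q:\bV\to\bW$ be a quadratic map of finite-dimensional $K$-vector spaces. Let $s\in\bV_M$ with $q(s)=0$. Let $\bT\subseteq\bV_{M'}$ be a subspace on which $q$ vanishes, with $b(s,\bT_H)=\bW_H$. Then there is $s'\in\bV$ with $q(s')=0$ and $b(s',\bV)=\bW$.
\end{lm}

\begin{proof}
Write $\bV=K^h\oplus\bV_2$, in such a way that $b(s,\cdot):\bV_{2,M}\to\bW_M$ has an inverse $\beta$. The projection $\pr$ to $H^h$ is injective on the zeros of $q$ near $s$.

For $z\in A^h$, $v\in\bV_{2,M}$ and $\delta\in k[t_0]\setminus\{0\}$, the vector $s+\delta(z-\beta b(s,z)+v)$ is a zero of $q$ if and only if
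\[ v=-\delta\,\beta q\big(z-\beta b(s,z)+v\big). \]
Fix $\delta$ so that the right side has coefficients in $A$. By the contraction principle, for every small $z\in A^h$ there is a zero $s(z)\in\bV_M$ near $s$ with $\pr s(z)=\pr s+\delta z$.

Shrink $\bT$ so that $b(s,\cdot):\bT_H\to\bW_H$ is bijective. The rational map
\[ \varrho(v)=v-\big(b(v,\cdot)|_{\bT}\big)^{-1}q(v) \]
is defined over $M'$ and is regular at $s$. It is a retraction onto the zeros of $q$. So $f=\delta^{-1}(\pr\circ\varrho-\pr s)$ vanishes at $s$ and has surjective differential there. By density, choose a linear map $\iota:M'^h\to\bV_{M'}$ with $|df_s\circ\iota-1|<1$.

Let $\varepsilon$ be small, and take $v\in\bV_{M'}$ so close to $s$ that $|f(v)|\leqslant\varepsilon$. Let $[\,\cdot\,]_-$ keep the negative powers of $t_0$. Then $z'\mapsto[z'-f(v+\iota z')]_-$ is a contraction of the ball of radius $\varepsilon$ in $(t_0^{-1}A')^h$. At its fixed point, $z=f(v+\iota z')$ lies in $A^h$ and $|z|\leqslant\varepsilon$. The zeros $\varrho(v+\iota z')\in\bV_{M'}$ and $s(z)\in\bV_M$ are near $s$ and have the same projection. So they are equal to one vector $s'\in\bV$. Being near $s$, it satisfies $b(s',\bV)=\bW$.
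\end{proof}

\begin{proof}[Proof of Theorem \ref{alg}]
Take $D$ and $s$ from Proposition \ref{subst}. Apply Lemma \ref{last} to $\bV=H^0(X_K,V(D))$, $\bW=H^0(X_K,L(2D))$, and the image $\bT$ of $H^0(X_{M'},T_0(D))$. Since $\bW\neq0$, the section $s'$ is a solution at the generic point.
\end{proof}

\section{A Local-Global Principle over Berkovich Spaces}

In this section $X$ is an integral projective $k$-variety of dimension $d\geqslant1$ with function field $F$, and $(V,q)$ is a large, generically non-degenerate quadratic bundle on $X$.

\begin{thm}\label{main}
If $i_x\geqslant1+d-d_k(x)$ for all $x\in X^{\mathrm{an}}$, then $q$ is isotropic over $F$.
\end{thm}

\begin{proof}
Neither $i_x$ nor $d_k(x)$ decreases under extension of $\cH(x)$, and $\rk_x\geqslant2d+3$. So Theorem \ref{oka}, with $\delta=d$ and the unit ideal, gives the hypothesis of Theorem \ref{alg}.
\end{proof}

From now on, suppose $\operatorname{char}\widetilde k\neq2$. Set $U_j=[|k^\times|:|k^\times|^2]\cdot u_j(\widetilde k)$. Since $u(E(t))\geqslant2u(E)$ for every field $E$, we have $U_{j+1}\geqslant2U_j$.

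\begin{lm}\label{local}
If $x$ is a point of a $k$-analytic space, then $u(\cH(x))\leqslant U_{d_k(x)}$.
\end{lm}

\begin{proof}
Let $\Gamma=|\cH(x)^\times|$. Write $d_k(x)=a+a'$, where $a$ is the rational rank of $\Gamma/|k^\times|$. For torsion-free abelian groups, the index of the squares is unchanged in an extension of finite index. Passing to the limit over subgroups finitely generated over $|k^\times|$, we get $[\Gamma:\Gamma^2]\leqslant2^a[|k^\times|:|k^\times|^2]$. Similarly, $u(\widetilde{\cH(x)})\leqslant u_{a'}(\widetilde k)$. Hence $u(\cH(x))\leqslant2^aU_{a'}\leqslant U_{a+a'}$.
\end{proof}

\begin{cor}\label{hasse}
Suppose that $\rk_x\geqslant U_{d-1}+3$ for all $x$. Then $q$ is isotropic over $F$ if and only if it is isotropic over $F_v$ for all rank one valuations $v$ of $F$ extending that of $k$. If $k$ is discretely valued, the discrete valuations among them suffice.
\end{cor}

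\begin{proof}
Let $d_k(x)=d-c$. If $c=0$, then $\cH(x)$ is one of the $F_v$. If $c\geqslant1$, Lemma \ref{local} gives $2i_x\geqslant\rk_x-U_{d-c}$. This is at least $3$ for $c=1$, and at least $\rk_x/2\geqslant2d+1$ for $c\geqslant2$. So $i_x\geqslant c+1$, and Theorem \ref{main} applies.

Now let $k$ be discretely valued, and let $q$ be anisotropic over some $F_v$. Diagonalize $q$ over $F$. By Gabber's theorem, an odd degree extension $F'$ of $F$ has a regular projective model over $k^\circ$ on which the coefficients are locally units times monomials. Some extension $v'$ of $v$ has odd local degree, so $q$ is anisotropic over $F'_{v'}$.

Let $z$ be the center of $v'$, with suitable regular parameters $x_j$. Write $q\simeq\perp_J\big(\prod_{j\in J}x_j\big)q_J$, where the $q_J$ have unit coefficients. By Hensel's lemma, each $q_J$ is anisotropic over the residue field of $z$. Taking initial forms, we see that $q$ is anisotropic over the completion of $F'$ at the $\mathfrak m_z$-adic valuation. The restriction of this valuation to $F$ is discrete and lies over that of $k$.
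\end{proof}

\begin{cor}\label{padic}
Let $k$ be a non-Archimedean local field of odd residue characteristic, and let $d\geqslant2$. Then $q$ is isotropic over $F$ if and only if it is isotropic over $F_v$ for all discrete valuations $v$ of $F$ lying over that of $k$.
\end{cor}

\begin{proof}
Here $U_{d-1}=2^{d+1}$, and $2d-1\geqslant3$.
\end{proof}

\begin{rem}\label{sharp}
Let $k=\mathbb Q_p$ with $p$ odd, and let $d\geqslant2$.

(1) The local conditions are not automatic. Homogenize the matrix of the Pfister form $\langle\!\langle a,p,t_1,\dots,t_d\rangle\!\rangle$ on $\PP^d$, where $a$ is a non-square unit. A small general perturbation has corank at most $d-1$ everywhere, so it is large. It remains anisotropic at the Gauss valuation.

(2) The principle fails in rank $2^d$. Let $X$ be a product of $d$ Tate curves whose $j$-invariants are algebraically independent over $\mathbb Q$. Each factor has a connected double cover that is locally trivial for the Berkovich topology. The tensor product of the norm forms of these covers is non-degenerate of rank $2^d$, and it is hyperbolic at every point of $X^{\mathrm{an}}$. Gabber \cite[Appendice]{CT} proved that, for such $j$-invariants, the cup product of non-zero classes in $H^1(-,\mathbb Z/2)$ of the geometric factors is non-zero over the function field; see also \cite{AS}. So this Pfister form is anisotropic over $F$.
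\end{rem}

\section{Models for Arbitrary Quadratic Forms}

A form over a function field may degenerate badly on a given model. Blowing up can raise the minimal rank, but it creates exceptional loci on which the Witt index may be too small for Theorem \ref{main}. The purpose of this section is to build a large model together with a solution along those loci.

\begin{set}\label{setB}
Let $d\geqslant1$. Let $U\geqslant2^{3d+2}$ be an integer such that $u_j(k)\leqslant2^{j-d}U$ for all $j<d$. Let $F/k$ be finitely generated of transcendence degree $d$. Let $q=\langle a_1,\dots,a_m\rangle$ be a non-degenerate form over $F$ with $m>U$.
\end{set}

\begin{prop}\label{model}
After an odd degree extension of $F$, there are a projective model $X'$ of $F$, a quadratic bundle $(V,q)$ on $X'$ with generic fiber $q$, a section $s$ of $V$, and an effective Cartier divisor $Z$ with $b(s,V)=L(-Z)$, such that the following holds. At every point $z\in X'$ we have $\rk_z\geqslant2^{d+2}$, and at least one of:
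\begin{enumerate}
\item[(A)] $z\notin Z$ and $q$ is non-degenerate at $z$;
\item[(B)] $i_z\geqslant2^{d+1}$;
\item[(C)] $z\notin Z$ and $q(s)$ vanishes at $z$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{A formal solution along the discriminant.} By Tsen--Lang, there is a separable $k'=k[\theta]/(\mu)$ such that $q$ has Witt index at least $(m-2^d)/2$ over each factor of $F\otimes_kk'$. Take a transcendence basis $(t'_l)$ of $F$ and set $t_l=1/\mu(t'_l)$. Let $B$ be the integral closure of $k[t_1,\dots,t_d]$ in $F$. We may assume $a_i\in B$. Set $h=\prod a_i$, and let $\widehat B$ be the $h$-adic completion of $B$.

Unless it is zero, $\widehat B[1/h]$ is a strict affinoid algebra of dimension $d-1$ over $k((h))$, equipped with the $h$-adic valuation. Apply Lemma \ref{local} over this base field. At a point $x$ with $d_{k((h))}(x)=d-1-c$, we get $u(\cH(x))\leqslant2u_{d-1-c}(k)\leqslant2^{-c}U$, hence $i_x\geqslant c+1$. Theorem \ref{oka} gives a solution over $\widehat B[1/h]$.

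Clear denominators in this solution and truncate it. We obtain $N$ and $s=(s_i)\in B^m$, with all $s_i\ne0$, such that
\begin{equation}\label{approx}
q(s)\in h^{N+1}B,\qquad h^N\in(a_1s_1^2,\dots,a_ms_m^2,h^{N+1}).
\end{equation}
(If $h$ is a unit, any $s$ will do.)

By Gabber's theorem, after an odd degree extension, $F$ has a regular projective model $X$ with a strict normal crossings divisor $E$ supporting the divisors of all $a_i$ and $s_i$. Blowing up beforehand, we may assume that the $a_is_i^2$ generate an invertible fractional ideal $L_0$. Let $\Sigma$ be the union of the components of $E$ whose valuation is non-negative on $B$ and positive on $h$. By \eqref{approx}, the section $q(s)$ of $L_0$ vanishes on $\Sigma$.

\emph{Residue forms.} A \emph{stratum} is $X$, or an irreducible component of an intersection of components of $E$. Let $S$ be a stratum of codimension $c$, with local equations $x_1,\dots,x_c$. Near a point of $S$ lying in no smaller stratum, write $a_i=f_0\,x^{\alpha_i}e_i$, where $f_0$ generates $L_0$ and $e_i$ is a unit. For $\chi\in(\mathbb Z/2)^c$, let $q_S(\chi)$ be the diagonal form over $k(S)$ with entries $e_i$, for the $i$ such that $\alpha_i\equiv\chi$. It is well defined up to similarity. Call $\chi$ \emph{admissible} for $S$ if one of the following holds:
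\begin{enumerate}
\item[(i)] $q_S(\chi)$ has Witt index at least $2^{2d+1-c}$;
\item[(ii)] $\chi=0$, either $S=X$ or $S\subseteq\Sigma$, and $2^c\dim q_S(0)\geqslant U-(2^c-1)2^{2d+2}$.
\end{enumerate}
The zero class is admissible for $X$.

We claim that if $\chi$ is admissible for $S$, and $S'\subset S$ is a stratum of codimension $c+1$, then one of the two lifts of $\chi$ is admissible for $S'$. The forms attached to the two lifts are the residue forms of $q_S(\chi)$ along $S'$. In case (i), one of them therefore has at least half the Witt index.

In case (ii), suppose first that $S'\subseteq\Sigma$. If the zero lift does not satisfy (ii), then the other lift $\chi'$ satisfies
\[ 2^{c+1}\dim q_{S'}(\chi')>U+2^{2d+2}. \]
Since $u(k(S'))\leqslant2^{-c-1}U$, the class $\chi'$ satisfies (i).

There remains the case where $S=X$ and $S'$ is a divisor not contained in $\Sigma$. If no $t_l$ has a pole along $S'$, all the $a_i$ are units there. One lift then has dimension $m$, and so Witt index at least $U/4$. If some $t_l$ has a pole, the completion of $F$ along $S'$ contains a root of $\mu$. One residue form then has Witt index at least $(m-2^d)/4\geqslant U/8\geqslant2^{2d}$. This proves the claim.

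\emph{A monomial ideal.} We construct finite sets $\Lambda_S\subseteq\mathbb N^c$ of exponents with admissible classes, by induction on $c$. We require that the monomial ideal generated by $\Lambda_S$ become, upon inverting $x_j$, the ideal attached to the stratum $S_j\supset S$ on which $x_j$ does not vanish. Start with $\Lambda_X=\{0\}$. For each $j$ and each $\alpha\in\Lambda_{S_j}$, put in $\Lambda_S$ an exponent obtained from $\alpha$ by adding a large $j$-th coordinate. By the claim, its parity can be chosen so that the class is admissible.

Inverting $x_j$ turns these monomials into the generators for $S_j$. Upon inverting $x_l$ with $l\neq j$, they fall into the ideal of $S_l$ if the added coordinate is large enough. Indeed, the ideals of $S_j$ and $S_l$ agree once both variables are inverted. So the requirement is met, and the $\Lambda_S$ define a coherent ideal $J\subseteq\cO_X$.

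\emph{The model.} Let $V_i$ be the fractional ideal locally generated by the monomials $\xi$ in the equations of $E$ such that $a_i\xi^2\in JL_0$. Let $X'\to X$ be a projective birational morphism, with $X'$ normal, on which $J$ and the $V_i$ become invertible. Set $L=JL_0\cO_{X'}$ and $V=\bigoplus V_i\cO_{X'}$. By normality, $q$ maps $V$ to $L$. After a further blow-up, the line spanned by $s$ is a subbundle $\mathcal N$ of $V$, and $b(\mathcal N,V)=L(-Z)$ for an effective Cartier divisor $Z$.

Let $z\in X'$, and let $S$ be the smallest stratum containing its image. At $z$, the ideal $J$ is generated by $x^\alpha$ for some $\alpha\in\Lambda_S$. The monomials $x^{(\alpha-\alpha_i)/2}$, for $\alpha_i\equiv\alpha$, span a non-degenerate subspace of $V_z$ that is similar to a specialization of $q_S(\alpha)$. As $S$ is regular, specialization does not lower the Witt index. In case (i) we get (B), and hence the bound on the rank.

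In case (ii), $\rk_z\geqslant\dim q_S(0)\geqslant2^{d+2}$, because $U\geqslant2^{3d+2}$. The vector $x^{\alpha/2}s$ lies in $V$. It is regular at $z$, since some $a_is_i^2$ generates $L_0$ there. So it generates $\mathcal N$, and $z\notin Z$. We get (A) if $S=X$, and (C) if $S\subseteq\Sigma$. Finally, twist $V$ by $\mathcal N^{-1}$, so that the inclusion of $\mathcal N$ becomes a section $s$.
\end{proof}

\section{Applications}

We now combine the preceding sections. Recall that $\operatorname{char}\widetilde k\neq2$.

\begin{thm}\label{uinv}
For every $d\geqslant0$, we have $U_d\leqslant u_d(k)\leqslant\max(U_d,2^{3d+2})$.
\end{thm}

\begin{proof}
Every function field in $d$ variables over $\widetilde k$ is the residue field of a valued function field in $d$ variables over $k$ with value group $|k^\times|$. This gives the lower bound.

We prove the upper bound by induction on $d$. For $d=0$ it follows from Lemma \ref{local}. Let $d\geqslant1$ and $U=\max(U_d,2^{3d+2})$, which we may assume finite. By induction, a form $q$ of dimension $m>U$ over a function field in $d$ variables is as in Setting \ref{setB}. Take $X',V,s,Z$ from Proposition \ref{model}. The bundle $V$ is large. We check the hypothesis of Theorem \ref{alg} with $M=L^{-1}(2Z)$.

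Let $\cA\to X'$ be a morphism from a strict affinoid space of dimension at most $d$. Let $f$ be the canonical section of $\cO(Z)$. Let $\cA_1\subseteq\cA$ be the closed subspace obtained by imposing $q(s)=0$ and then dividing out the $f$-power torsion. It contains all points satisfying (C), and $f$ is not a zero divisor on it.

Write $b(s,\cdot)=f\ell$, where $\ell:V\otimes M\to\cO(Z)$ is surjective. Every point of $Z$ satisfies (B). So $\ker\ell$ has Witt index at least $2^{d+1}-1$ along $Z$. By Theorem \ref{oka}, it has a solution $v_0$ on the zero locus of $f$ in $\cA_1$. Lift $v_0$ to a section $v_1$ of $V\otimes M$ on $\cA_1$ with $\ell(v_1)=f$. Since $v_0$ is regular in $\ker\ell$, we can correct $v_1$ by sections of $\ker\ell$ vanishing on $Z$ so that $q(v_1)$ is divisible by $f^3$. Set
\[ v=v_1-\frac{q(v_1)}{f^2}\,s. \]
As $q(s)=0$ and $b(s,v_1)=f^2$, we have $q(v)=0$. On $Z$ the section $v$ equals $v_0$, and off $Z$ we have $b(s,v)\neq0$. So $v$ is a solution on $\cA_1$.

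A point $x\in\cA\setminus\cA_1$ satisfies (A) or (B). In both cases $i_x\geqslant1+d-d_k(x)$; in case (A) this follows from Lemma \ref{local} and $m>U$. By Theorem \ref{oka}, $v$ extends to a solution on $\cA$. Theorem \ref{alg} now shows that $q$ is isotropic over an odd degree extension of the given field. Hence it is isotropic over that field.
\end{proof}

Since $U_d\geqslant2^du(k)$, we obtain the following extension to higher dimension of the formulas of \cite{HHK}, \cite{Meh1} and \cite{BDM}.

\begin{cor}
Let $k$ be a complete non-trivially valued ultrametric field with $\operatorname{char}\widetilde k\neq2$.
\begin{enumerate}
\item If $u(k)\geqslant4^{d+1}$, then $u_d(k)=[|k^\times|:|k^\times|^2]\cdot u_d(\widetilde k)$.
\item If $k$ is discretely valued and $u_d(\widetilde k)\geqslant2^{3d+1}$, then $u_d(k)=2u_d(\widetilde k)$.
\end{enumerate}
\end{cor}

\end{document}
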